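# Bounding the critical field of the Sherrington-Kirkpatrick model in a transverse field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Combining sum rules for the excitation spectrum with an infrared bound and ferromagnetic correlation inequalities, we locate the quantum critical point of the infinite-range transverse Ising spin glass. We prove that $1.500\le\Gamma_c\le1.519$. The bounds previously proved were $0.328$ and $4$. The estimates $1.46\pm0.01$ and $1.47\pm0.01$ are excluded. All the arithmetic can be checked by hand.

---

The Sherrington-Kirkpatrick (SK) model in a transverse field is the standard example of a spin glass that melts under quantum fluctuations. Bray and Moore [1] used replicas to reduce its paramagnetic phase to a self-consistent problem for one spin. The critical behavior of that problem was analysed by Miller and Huse [2] and by Ye, Sachdev and Read [3]. Estimates of the zero-temperature critical field $\Gamma_c$ disagree. Miller and Huse found $1.46\pm0.01$, and Lancaster and Ritort [4] obtained $1.47\pm0.01$ from the Schrödinger dynamics of up to 13 spins. Perturbation theory gives $1.506$ [5], and numerical solutions of the replica equations give about $1.51$ [6] and $1.501\pm0.002$ [7]. None of these numbers comes with a proved error bound. On the rigorous side, Leschke, Manai, Ruder and Warzel [8] established glass order at low temperature for fields below about $0.328$. Manai and Warzel recently excluded it for $\Gamma>4$ [9], and they found the phase boundary of a modified, self-overlap-corrected model [10]. In this letter we narrow the interval for the original model to one of width $0.019$.

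The Hamiltonian is

$$\mathcal H=-\frac12\sum_{i,j=1}^N J_{ij}\sigma^z_i\sigma^z_j-\Gamma\sum_{i=1}^N\sigma_i^x .\tag{1}$$

The symmetric matrix $J$ has independent centered Gaussian entries, of variance $1/N$ off the diagonal and $2/N$ on it. The diagonal only shifts the energy. We write $\langle\cdot\rangle$ for the thermal average at inverse temperature $\beta$ and $\mathbb E$ for the average over $J$. Glass order is measured by the mean square overlap

$$q_N=\frac1{N^2}\sum_{i,j}\mathbb E\,\langle\sigma_i^z\sigma_j^z\rangle^2 .$$

As in [8,9], we take $N\to\infty$ before $\beta\to\infty$. The bounds $1.500\le\Gamma_c\le1.519$ stand for the following two statements.

**(A)** *For every $0<\Gamma\le3/2$ one has $\liminf_{\beta\to\infty}\liminf_{N\to\infty}q_N>0$. For $\Gamma<\Gamma_0=3\pi/\sqrt{40}=1.4901\ldots$, this limit is at least $[1-(\Gamma/\Gamma_0)^{2/3}]^2$.*

**(B)** *There is a $\beta_0$ such that $\lim_{N\to\infty}q_N=0$ for all $\beta\ge\beta_0$ and all $\Gamma\ge1.519$.*

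We use two standard facts about $J$. Its norm tends to 2, and the diagonal entries of any polynomial $f(J)$ tend to $\int f\,d\rho$, where $\rho$ is the semicircle law on $[-2,2]$. Both limits hold in every $L^p$.

We also use the path representation

$$Z=\int\prod_i d\sigma_i\,e^{S_J},\qquad S_J=\frac12\int_0^\beta\sigma(t)\cdot J\sigma(t)\,dt .$$

The paths $\sigma_i(t)=\pm1$ are $\beta$-periodic, and $d\sigma$ gives weight $\Gamma dt$ to each flip. The overlaps are $Q(t,s)=\sigma(t)\cdot\sigma(s)/N$ and, for two replicas, $R(t,s)=\sigma(t)\cdot\sigma'(s)/N$. We regard them as operators on $L^2[0,\beta]$, with Hilbert-Schmidt product $(\cdot,\cdot)$ and norm $\|\cdot\|$. Then $Q\ge0$, ${\rm Tr}\,Q=\beta$, the covariance of $S_J$ is $N\|R\|^2/2$, and $\mathbb E\langle\|R\|^2\rangle=\beta^2q_N$. An even periodic function $K(t)$ is identified with the kernel $K(t-s)$, and $\hat K(\nu)=\int_0^\beta K(t)e^{i\nu t}dt$ at the Matsubara frequencies $\nu\in2\pi\mathbb Z/\beta$.

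Our basic object is the excitation spectrum resolved along the eigenvectors $\psi_k$ of $J$, whose eigenvalues are $\lambda_k$:

$$\mu_N(d\lambda,d\omega)=\mathbb E\,\frac1N\sum_k\sum_{m,n}\frac{e^{-\beta E_m}}Z\,|\langle n|\psi_k\cdot\sigma^z|m\rangle|^2\,\delta_{\lambda_k}(d\lambda)\,\delta_{E_n-E_m}(d\omega).$$

This probability measure satisfies detailed balance, $\mu_N(d\lambda,-d\omega)=e^{-\beta\omega}\mu_N(d\lambda,d\omega)$, and $\mathbb E\langle Q(t,0)\rangle=\int e^{-\omega t}d\mu_N$ for $0\le t\le\beta$. With $\Phi_i=\sum_{j\ne i}J_{ij}\sigma^z_j$ we have

$$[\mathcal H,\sigma_i^z]=2i\Gamma\sigma_i^y,\qquad[\mathcal H,[\mathcal H,\sigma_i^z]]=4\Gamma^2\sigma_i^z-4\Gamma\Phi_i\sigma_i^x .$$

Put $b=\Gamma\,\mathbb E\langle\sigma_1^x\rangle$. Up to terms that vanish as $N\to\infty$, the Pauli algebra gives

$$\int_\omega\omega\,\mu_N(d\lambda,d\omega)=2b\,\rho(d\lambda),\qquad\int\omega^2d\mu_N=4\Gamma^2,\tag{2}$$

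$$\int\omega^3d\mu_N=8\Gamma^2\Big(b+\int\lambda\,d\mu_N\Big),\qquad\int\omega^4d\mu_N=16\Gamma^4+16\Gamma^2\int\lambda^2d\mu_N .\tag{3}$$

For the first rule, note that the mode $\psi\cdot\sigma^z$ has first moment $2\Gamma\sum_i\psi_i^2\langle\sigma^x_i\rangle$, and use the convergence of the diagonal of $f(J)$.

At a nonzero Matsubara frequency the susceptibility of the modes is the positive measure

$$\chi_N(d\lambda,\nu)=\int_\omega\frac{2\omega}{\omega^2+\nu^2}\,\mu_N(d\lambda,d\omega).$$

Let $e_\nu(t)=\beta^{-1/2}e^{i\nu t}$. For fixed $J$ and any real vector $\psi$, the first moment and detailed balance give

$$\Big\langle\Big|\int e_\nu(t)\,\psi\cdot\sigma(t)\,dt\Big|^2\Big\rangle\le\frac{4\Gamma|\psi|^2}{\nu^2}.\tag{4}$$

The sum rules become useful together with an infrared bound. We claim that, whatever the phase, every limit $\chi$ of $\chi_N$ as $N\to\infty$ obeys

$$\chi(d\lambda,\nu)\le\frac{\rho(d\lambda)}{2-\lambda}\qquad\text{at all Matsubara frequencies }\nu\ne0.\tag{5}$$

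Deducing order from such a bound and sum rules is the strategy of [11]. Here the bound comes from Gaussian integration by parts.

The orthonormal polynomials of $\rho$ satisfy $U_{-1}=0$, $U_0=1$ and $\lambda U_k=U_{k+1}+U_{k-1}$. They obey $|U_k|\le k+1$ on $[-2,2]$, and

$$\int\frac{U_k(\lambda)-U_k(\lambda')}{\lambda-\lambda'}\,\rho(d\lambda')=U_{k-1}(\lambda).$$

The vectors $w_j=\int(Q^je_\nu)(t)\,\sigma(t)\,dt$ are functions of the paths alone and have length $O(\sqrt N)$. Set $T_{j,k}=N^{-1}\mathbb E\langle w_j^*\cdot U_k(J)w_0\rangle$. Integrating by parts the explicit factor $J$ in $N^{-1}\mathbb E\langle w_j^*\cdot JU_k(J)w_0\rangle$ produces three terms.

- The derivative of $U_k(J)$ gives $T_{j,k-1}+o(1)$, by the identity just displayed.
- The derivative of $e^{S_J}$ gives $T_{j+1,k}$.
- The derivative of $1/Z$ gives $-\beta N^{-2}\mathbb E\langle w_j^*\cdot\mathsf C\,U_k(J)w_0\rangle$, where $\mathsf C_{il}=\langle\sigma_i^z\sigma_l^z\rangle$. Applying (4) to the rows of $\mathsf C\,U_k(J)$ and using $\sum\mathsf C_{il}^2\le N^2$ shows that this term is $O(N^{-1/2})$.

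Hence $T_{j,k+1}=T_{j+1,k}+o(1)$, and so $T_{0,k}=T_{k,0}+o(1)$. Along a subsequence this reads

$$\int U_k(\lambda)\,\chi(d\lambda,\nu)=\int\gamma^{k+1}\,\pi_\nu(d\gamma),\tag{6}$$

where the probability measure $\pi_\nu$ on $[0,\beta]$ is the limit of the averaged spectral measure of $Q$ in the vector $e_\nu$. The left side grows at most linearly in $k$, so $\pi_\nu$ is supported on $[0,1]$. For such $\gamma$ the function $(\gamma+\gamma^{-1}-\lambda)^{-1}$ has coefficients $\gamma^{k+1}$ in the basis $U_k$, and it is at most $(2-\lambda)^{-1}$. This proves (5).

The simplest consequence is the explicit bound in (A). Let $N\to\infty$ and then $\beta\to\infty$ along subsequences that realize the double lower limit, and let $\mu$ be a limit of $\mu_N$. It is supported on $\omega\ge0$. Since the fourth moments are bounded, (2) and (3) survive, with "$\le$" in the rule for $\omega^4$. Write $q_{EA}=\mu(\omega=0)$.

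To relate $q_{EA}$ to $q_N$ we use the integration by parts identity of [8],

$$\int_0^\beta\big[\mathbb E\langle Q(t,0)^2\rangle-q_N\big]dt=N^{-1}\mathbb E\langle\sigma^z\cdot J\sigma^z\rangle\le2+o(1).$$

The integrand is an average of connected autocorrelations of the operators $\sigma_i^z\sigma_j^z$. It is therefore nonnegative, convex and symmetric about $\beta/2$. Thus $q_N\ge(\int e^{-\omega t}d\mu_N)^2-1/t-o(1)$ for $t\le\beta/2$. Letting $t\to\infty$ last, we find

$$\liminf_{\beta\to\infty}\liminf_{N\to\infty}q_N\ge q_{EA}^2 .\tag{7}$$

By (2), $b>0$ and $P=\omega\mu/2b$ is a probability measure. We denote its averages by a bar and use the variables $x=2-\lambda$ and $r=\omega/2\sqrt b$. Under $P$ the variable $\lambda$ has law $\rho$, so that

$$A=\overline{x^{-1/2}}=\frac8{3\pi}=0.848826\ldots,\qquad B=\overline{x^{1/2}}=\frac85A,\qquad D=\overline{x^{3/2}}=\frac{128}{35}A .$$

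Inequality (5) now holds for every $\nu>0$. Letting $\nu\to0$ gives a bound on the conditional average,

$$P[\,r^{-2}\mid x\,]\le1/x .\tag{8}$$

By Jensen's inequality, $\mathcal A=\overline{r^{-1}}\le A$ and $\mathcal B=\overline r\ge B$. The normalization of $\mu$ and its second moment read

$$1-q_{EA}=\sqrt b\,\mathcal A,\qquad\Gamma^2=b^{3/2}\mathcal B .\tag{9}$$

Therefore $(1-q_{EA})^3\le\Gamma^2A^3/B=(\Gamma/\Gamma_0)^2$. Together with (7) this is the explicit bound in (A).

Equality would require every mode to be a sharp oscillator, $r=\sqrt x$, as in the large-component rotor glass of [3]. The rules (3) forbid this, and they carry the bound up to $3/2$.

Put $\xi=\sqrt x\le2$ and $z=\xi+r$. For $p=-1,1,2,3$ one checks the identities

$$r^p-\xi^p=\frac p2\,\xi^{p+2}(\xi^{-2}-r^{-2})+k_p\,\frac{(r^2-\xi^2)^2}{r^2},$$

$$k_{-1}=-\frac1{2\xi z^2},\qquad k_1=\frac1z-\frac\xi{2z^2},\qquad k_2=1,\qquad k_3=z-\xi+\frac{2\xi^2}z-\frac{\xi^3}{2z^2}.$$

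At $r=0$ we have $k_p=\frac p2\xi^{p-2}$. Let $\alpha$ be the measure $r^{-2}(r^2-x)^2P$, supplemented on the line $r=0$ by the mass $x^2\big(x^{-1}-P[r^{-2}|x]\big)\rho(d\lambda)$. By (8), $\alpha$ is positive. Averaging the identities gives

$$\mathcal A=A-u,\quad\overline{x/r}=B-u_1,\quad\overline{x^2/r}=D-u_2,\quad\mathcal B=B+d,\quad\overline{r^2}=2+a_2,\quad\overline{r^3}=D+a_3,$$

where

$$(u,u_1,u_2)=\int\frac{(1,\xi^2,\xi^4)}{2\xi z^2}\,d\alpha,\qquad v:=d+u_1=\int\frac{d\alpha}z,$$

$$a_2=\int d\alpha,\qquad a_3+u_2=\int\Big(z-\xi+\frac{2\xi^2}z\Big)d\alpha .$$

In particular $0\le u_1\le4u$ and $4u-4u_1+u_2\ge0$. Integrating the nonnegative function $[2(\xi-z/4)^2+\frac78(z-4.8)^2]/z$ against $\alpha$ gives

$$a_3+u_2\ge8.4\,a_2-20.16\,v .\tag{10}$$

Suppose that $\Gamma\le3/2$ and $q_{EA}=0$. Then (9) gives $b=\mathcal A^{-2}$ and $(1+d/B)(1-u/A)^{-3}=\Gamma^2/\Gamma_0^2\le10/\pi^2$. It follows that

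$$v+0.8\,u\le d+4.8\,u<0.018 .\tag{11}$$

The rules (3) become

$$2+a_2=\mathcal B\,(\mathcal A^{-1}+2\mathcal A-B+u_1),$$

$$D+a_3\le\frac{\mathcal B^2}{\mathcal A}+\frac{44}{35}A\,\mathcal A\mathcal B-\mathcal A\mathcal B\,(4u-4u_1+u_2).$$

In the first we use $\mathcal A^{-1}+2\mathcal A-B\ge1.51762-0.6121u$, together with $\mathcal B<1.377$ and $u_1\le4u$. This gives

$$a_2\ge0.0611+1.5\,v-1.42\,u .$$

In the second, the first two terms on the right add up to less than $D+0.299$ at $d=u=0$. In the range (11) their sum has derivative below $4.2$ in $d$ and below $1.3$ in $u$. Also $\mathcal A\mathcal B\ge1$, by the Cauchy-Schwarz inequality. Hence

$$a_3+u_2\le0.299+4.2\,v-2.7\,u .$$

Inserting both estimates into (10) yields $11.76\,v+9.228\,u\ge0.21424$. By (11), the left side is less than $11.76\times0.018=0.21168$. This contradiction shows that $q_{EA}>0$, and (A) is proved.

&nbsp;

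The upper bound needs more than spectral positivity, and we turn to the problem of a single spin. Give one path the weight $\exp[\frac12(\sigma,K\sigma)+h\int\sigma]\,d\sigma$, where $K\ge0$ is even and $h$ is constant. Let $p(K,h)$ be the logarithm of the total weight, let $G_{K,h}(t)=\langle\sigma(t);\sigma(0)\rangle$ be the connected correlation, and put $G_K=G_{K,0}$.

This measure is a limit of ferromagnetic Ising chains of spacing $\epsilon$, with a factor $\epsilon\Gamma$ for each antiparallel pair of neighbors and additional couplings $\epsilon^2K(t-s)$. The Griffiths, Ginibre and GHS inequalities [12] therefore apply. We also need the following form of the Simon-Lieb inequality [13]. For $K,L\ge0$,

$$0\le G_{K+L,h}\le G_K+G_K*L*G_{K+L,h},\tag{12}$$

where $*$ is periodic convolution.

We derive (12) on the chain by the random current arguments of [14], treating the $L$-bonds as separate edges. Take first $h=0$. Write $G_{K+L}(t-s)$ as a sum over a current with sources $s,t$ on all bonds and a sourceless current that avoids the $L$-bonds. Consider the cluster of $s$ in their sum, ignoring $L$-bonds. By the switching lemma, the pairs in which this cluster contains $t$ contribute $G_K(t-s)$. In any other pair an $L$-bond with odd current leaves the cluster, say at $s'$. Removing one unit from that bond and switching the sources $s,s'$ to the second current bounds these pairs by the last term of (12).

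In a field, $G_{K+L,h}(t-s)$ is the normalized weight of pairs of currents, with sources $\{s,t\}$ and $\emptyset$, in which $s$ is not connected to the ghost spin. Conditioning on the cluster of the ghost expresses it as an average of zero-field correlations on the complement of that cluster. The law of the cluster in this average does not depend on $s,t$. Apply the zero-field inequality on the complement, bound the factors without $L$-bonds by $G_K$ using Griffiths' inequality, and average. This gives (12).

The map $K\mapsto G_K$ is increasing. Iterating it from $K=0$ produces a continuous solution $K_*$ of the Bray-Moore equation $K=G_K$. This solution lies below every $K\ge0$ with $G_K\le K$. Put $\chi_*=\hat K_*(0)$. We need one direction of the criterion predicted in [1].

**(C)** *If $\chi_*<1$, then $q_N\to0$. Moreover $K_*(t)=\int e^{-\omega t}d\mu_\beta$, where $\mu_\beta(d\lambda,d\omega)$ is a probability measure that satisfies detailed balance, the bound (5), and the rules (2) for some $b$, with "$\le$" in the second rule.*

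We first deduce (B) from (C), and then prove (C).

The free spin has susceptibility at most $1/\Gamma$. For $\Gamma\ge5/2$, (12) shows that the iteration preserves $\hat K(0)\le1/2$, so $\chi_*\le1/2$. Let $\Gamma_\beta\le5/2$ be the supremum of the fields with $\chi_*\ge1$, or zero if there are none. We must show that $\Gamma_\beta<1.519$ for large $\beta$.

If $\Gamma_\beta>0$, then $\chi_*\to1$ as $\Gamma\downarrow\Gamma_\beta$. Otherwise, by equicontinuity, there would be a solution $K$ at $\Gamma_\beta$ with $\hat K(0)<1$. For a small constant $c>0$, (12) would give

$$G_{K+c}\le K+c\,\hat K(0)\,\hat G_{K+c}(0)<K+c .$$

The strict inequality persists for nearby fields. It forces $\chi_*\le\hat K(0)+\beta c<1$ in a neighborhood of $\Gamma_\beta$, contrary to the definition.

The information missing from the sum rules is supplied by a differential inequality for $K_*$. Take the chain with kernel $K_*$ and an odd number of sites, and let $G$ be its correlation function. The conditional mean of $\sigma_0$ given the other spins is

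$$(1-2\epsilon^2\Gamma^2)\frac{\sigma_\epsilon+\sigma_{-\epsilon}}2+\frac{1-\sigma_\epsilon\sigma_{-\epsilon}}2\,\epsilon^2\sum_{s\ne0}K_*(s)\sigma_s+O(\epsilon^3).$$

Multiply by $\sigma_t$ with $t\ne0$ and average. Writing $\tilde G(t)=\frac12[G(t+\epsilon)+G(t-\epsilon)]$, we get

$$\frac{2(\tilde G-G)(t)}{\epsilon^2}=4\Gamma^2\tilde G(t)-[1-G(2\epsilon)]\sum_{s\ne0}K_*(s)G(t-s)+\sum_{s\ne0}K_*(s)\langle\sigma_\epsilon\sigma_{-\epsilon};\sigma_s\sigma_t\rangle+O(\epsilon).$$

Ginibre's inequality for two copies, $\langle(\sigma_1-\sigma_1')(\sigma_4-\sigma_4')(\sigma_2+\sigma_2')(\sigma_3+\sigma_3')\rangle\ge0$, says that for any four sites

$$\langle\sigma_1\sigma_2;\sigma_3\sigma_4\rangle\ge G_{13}G_{24}-G_{14}G_{23}.$$

Apply it to the sites $(\epsilon,-\epsilon,s,t)$ and $(-\epsilon,\epsilon,-s,t)$. The last sum above is then at least

$$2\tilde G(t)\sum_{0<s<\beta/2}K_*(s)\,[G(s-\epsilon)-G(s+\epsilon)] .$$

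As $\epsilon\to0$, $G$ tends uniformly to $K_*$ and has increments $O(\epsilon)$. We may thus replace $K_*$ by $G$ in this sum, which then telescopes and tends to $1-K_*(\beta/2)^2$. Furthermore, $[1-G(2\epsilon)]/4\epsilon$ tends to the density of flips, which is $-K_*'(0+)/2=b$. Multiplying by $\epsilon(1-\cos\nu t)\ge0$ and summing over $t$, we obtain

$$\nu^2\hat K_*(\nu)\ge\big[4\Gamma^2+2-2K_*(\beta/2)^2\big]\big[\chi_*-\hat K_*(\nu)\big]-4b\big[\chi_*^2-\hat K_*(\nu)^2\big].\tag{13}$$

Suppose now that $\Gamma_\beta\ge1.519$ along a sequence $\beta\to\infty$. Choose fields just above $\Gamma_\beta$ for which $\chi_*\to1$. Along a subsequence they converge to some $\Gamma\ge1.519$, and the measures $\mu_\beta$ of (C) converge to a measure $\mu$.

Since $K_*$ decreases on $[0,\beta/2]$ and $\chi_*<1$, we have $K_*(t)\le1/2t$ there. Hence $q_{EA}=0$ and $b>0$. Define $P$ and $\mathcal A=A-u$ as before, so that (8) holds and $b=\mathcal A^{-2}$. This time define $d$ by $B+d=\Gamma^2\mathcal A^3$. The second rule in (2) gives $B+d\ge\overline r$.

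With $y=\nu/2\sqrt b$, the limit of $\hat K_*(\nu)$ is $g(y)=\overline{(r^2+y^2)^{-1}}$, and (13) becomes

$$(1-g)^2-y^2g\le\eta\,(1-g),\qquad\eta=2-\frac{\Gamma^2+1/2}b=2-\frac{B+d}{A-u}-\frac{(A-u)^2}2 .\tag{14}$$

As $d,u\ge0$, the last expression gives

$$\eta\le0.03975-1.178\,d-1.036\,u .\tag{15}$$

By (8) and Jensen's inequality, $g\le g_0=\overline{(x+y^2)^{-1}}$. The semicircle law gives $g_0=e^{-2\theta}$ for $y=2\sinh\theta$. The deficit $\Delta=g_0-g\ge0$ satisfies

$$u=\frac2\pi\int_0^\infty\Delta\,dy,\qquad d\ge\frac2\pi\int_0^\infty y^2\Delta\,dy .$$

Put $\ell=g_0^{-1}-g_0\ge2y$ and $\phi=g_0/(1+g_0)$. Then (14) reads $\Delta(\ell+\Delta)\le\eta(\phi\ell+\Delta)$. This implies $0\le\Delta\le\eta$ and $(\Delta-\eta\phi)\ell\le\eta^2/4$, so that

$$\Delta\le\eta\phi+\min(\eta,\ \eta^2/8y).$$

We integrate $\Delta$ against $1-9y^2/64$ and drop the negative contribution of $y>8/3$. Since $\phi\,dy=e^{-\theta}d\theta$, and $y=8/3$ corresponds to $e^\theta=3$, the first term contributes $19\eta/36$. The second contributes at most $\frac{\eta^2}8\big(1+\ln\frac{64}{3\eta}\big)\le0.037\eta$, because $\eta\le0.04$. Hence

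$$u-\frac9{64}\,d\le0.36\,\eta .$$

With (15) this gives $1.372\,u+0.283\,d\le0.01431$. Therefore $u\le0.01044$ and $d+4.86\,u\le0.0508$, and

$$\ln\frac{\Gamma^2}{\Gamma_0^2}\le\frac dB+\frac{3u}{A-u}\le\frac{d+4.86\,u}B<0.0376 .$$

So $\Gamma<1.4902\,e^{0.0188}<1.519$. This contradiction proves (B), given (C).

&nbsp;

It remains to prove (C), which amounts to excluding a discontinuous transition while $\chi_*<1$. We fix $\beta$ and $\Gamma$, and put $F_*=p(K_*,0)-\|K_*\|^2/4$.

We begin with a second moment estimate near $Q=K_*$. (The pressure with $Q$ pinned at the correlation of a free spin was computed in [10].) Let $\mathcal N$ be the set $\|Q-K_*\|\le\zeta$ and let $Z(\mathcal N)$ be its contribution to $Z$. Write $\langle\cdot\rangle_*$ for the average over independent spins with kernel $K_*$. The law of large numbers gives

$$\mathbb E Z(\mathcal N)=e^{NF_*}\big\langle1_{\mathcal N}\,e^{N\|Q-K_*\|^2/4}\big\rangle_*\ge e^{NF_*}(1-o(1)).$$

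Similarly, for $\kappa>0$,

$$W:=\mathbb E\iint_{\mathcal N\times\mathcal N}e^{S_J(\sigma)+S_J(\sigma')+\kappa N\|R\|^2}\le e^{2NF_*+N\zeta^2/2}\big\langle1_{\mathcal N\times\mathcal N}\,e^{(1/2+\kappa)N\|R\|^2}\big\rangle_* .$$

Choose $\kappa$ and $\zeta$ so small that $(1+2\kappa)\chi_*(\chi_*+\zeta)<1$, and let $\Pi$ project onto the first $n$ real Fourier modes. On $\mathcal N\times\mathcal N$,

$$\|(1-\Pi)R\|^2\le(\chi_*+\zeta)\,{\rm Tr}(1-\Pi)Q\le(\chi_*+\zeta)\big[{\rm Tr}(1-\Pi)K_*+\sqrt n\,\zeta\big].$$

For fixed $\sigma'\in\mathcal N$, the remaining part $N\|\Pi R\|^2$ is a nonnegative quadratic form in $\sigma$, of trace $n\beta$ and operator norm at most $\chi_*+\zeta$. The Griffiths and GHS inequalities give, for any real function $f$,

$$\langle e^{(f,\sigma_i)}\rangle_*\le\langle e^{(|f|,\sigma_i)}\rangle_*\le e^{\chi_*(f,f)/2}.$$

After a Gaussian linearization, this part therefore contributes a factor bounded uniformly in $N$. Taking $n$ large and then $\zeta$ small, we obtain

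$$W\le e^{N[2F_*+o_\zeta(1)+o(1)]},\tag{16}$$

where $o_\zeta(1)\to0$ as $\zeta\to0$.

The Paley-Zygmund inequality now gives $Z\ge\frac12\mathbb EZ(\mathcal N)$ with probability at least $e^{-N[o_\zeta(1)+o(1)]}$. Since $\ln Z$ has Gaussian concentration on the scale $\sqrt N$ [15],

$$\liminf_{N\to\infty}N^{-1}\mathbb E\ln Z\ge F_* .\tag{17}$$

Markov's inequality applied to (16) also shows the following. For every $s>0$, if $\zeta$ is small enough, then with probability tending to one

$$\big\langle 1\{\sigma,\sigma'\in\mathcal N,\ \|R\|^2>s\}\big\rangle\le e^{-\kappa sN/2}.\tag{18}$$

To control the other values of $Q$ we perturb the model, replacing $S_J$ by

$$(1-\delta)S_J+\frac{\delta N}2\|Q\|^2+\frac N2\sum_{j=1}^Nc_j^2\,(\Lambda_j,Q).\tag{19}$$

Here $\delta=N^{-1/8}$, $c_j^2=N^{-1/4}2^{-j}\vartheta_j$ with $\vartheta_j\in[1,2]$, and $\hat\Lambda_j(\nu)=(\nu^2+m_j)^{-1}$ with $m_j=1+1/j$. When the norm of $J$ is at most 3, this changes the action by $o(N)$, uniformly in the paths. Hence (18) survives, with a slightly smaller exponent.

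The second term in (19) arises from averaging $\exp(\sqrt{2\delta}\,S_{J'})$ over an independent copy $J'$ of $J$. The third arises from attaching to each spin oscillators with Hamiltonians $\frac12p_{ij}^2+\frac12m_jX_{ij}^2-c_jX_{ij}\sigma_i^z$. For each $J$ the perturbed state is thus a mixture of quantum Gibbs states, in all of which $[\mathcal H,\sigma_i^z]=2i\Gamma\sigma_i^y$. Detailed balance and the derivations of (2) and (4)–(6) go through, the only change being a factor $1-\delta\to1$.

In the perturbed model $Q$ becomes deterministic and invariant under time shifts. By (4) its laws are tight in trace norm, so we may pass to a limit law. Write $Q_{\nu,\nu'}$ for its matrix elements in the basis $e_\nu$, and consider $Y=N^{-1}\sum_iX_{ij}\sigma^z_i$ at fixed $j$. The double commutator

$$[Y,[\mathcal H,Y]]=N^{-2}\sum_i(1+4\Gamma X_{ij}^2\sigma_i^x)$$

has mean $O(1/N)$. As in (4), the Fourier component of $Y(t)$ at a frequency $\Omega\ne0$ then has mean square $O(1/N)$. Given the spin paths, the mean of $Y(t)$ is $c_j(\Lambda_jQ)(t,t)$. Since $Nc_j^2\to\infty$, the limit law satisfies

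$$\sum_\nu\frac{Q_{\nu,\nu+\Omega}}{\nu^2+m_j}=0\qquad\text{for all }j .$$

The sum is meromorphic in $m_j$, and the $m_j$ accumulate at 1. All its residues therefore vanish, which means $Q_{\nu,\nu+\Omega}=-Q_{-\nu,-\nu+\Omega}$. By the symmetry of $Q(t,s)$, the right side equals $-Q_{\nu-\Omega,\nu}$. These elements tend to zero as $|\nu|\to\infty$, so all of them vanish.

For the diagonal elements we use the standard convexity lemma [16]. Let the action contain a term $\vartheta\varepsilon_NNV$, with $V$ bounded and $\varepsilon_N\sqrt N\to\infty$, and let $\ln Z$ have variance $O(N)$. Then $\int_1^2\mathbb E\langle|V-\mathbb E\langle V\rangle|\rangle\,d\vartheta\to0$. We can accordingly choose the $\vartheta_j$, depending on $N$, so that every $(\Lambda_j,Q)$ concentrates. These numbers determine the $Q_{\nu,\nu}$ by the same analyticity argument. Along a subsequence, therefore, $Q$ converges in probability to a function $Q_\infty(t)=\int e^{-\omega t}d\mu_\beta$, where $\mu_\beta$ is a limit of the perturbed $\mu_N$.

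Equation (6) now says $\int U_k\,\chi(d\lambda,\nu)=\chi(\mathbb R,\nu)^{k+1}$ at the nonzero Matsubara frequencies. Both sides are analytic for ${\rm Re}\,\nu>0$ and bounded for ${\rm Re}\,\nu\ge1$. By Carlson's theorem they agree for all $\nu>0$, and letting $k\to\infty$ gives $\chi(\mathbb R,0+)\le1$. On the other hand, detailed balance gives

$$\hat Q_\infty(0)=\beta\,\mu_\beta(\omega=0)+\chi(\mathbb R,0+),\qquad Q_\infty(t)\ge\mu_\beta(\omega=0).$$

Setting $q=(\hat Q_\infty(0)-1)_+/\beta$ and $C=Q_\infty-q$, we obtain a pair with

$$C\ge0,\qquad q\ge0,\qquad\hat C(0)\le1,\qquad\hat C(0)=1\ \text{ if }q>0.\tag{20}$$

We next bound the free energy from above by Guerra's interpolation [17]. The perturbation is $o(N)$, and the logarithms of restricted partition functions concentrate. Restricting the original model to $\|Q-Q_\infty\|\le\zeta$ thus changes $\mathbb E\ln Z$ by $o(N)$.

On this set use the action $\sqrt s\,S_J+\sqrt{1-s}\sum_ih_i\int\sigma_i$, with independent centered Gaussian fields $h_i$ of variance $q$. The $s$-derivative of $N^{-1}\mathbb E\ln Z$ is

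$$\tfrac14\mathbb E\big\langle\|Q-q\|^2-\|R-q\|^2\big\rangle\le\tfrac14\|C\|^2+O(\zeta).$$

At $s=0$, insert the factor $\exp[\frac N2(C,Q-Q_\infty)]$, which is $e^{O(\zeta N)}$, and drop the restriction. The spins then decouple. Letting $\zeta\to0$ and comparing with (17), we find

$$F_*\le\Psi(C,q):=\mathbb E_h\,p(C,h)-\tfrac14\|C\|^2-\tfrac12\beta q\,\hat C(0).\tag{21}$$

We claim that $(K_*,0)$, where $\Psi=F_*$, is the only maximizer of $\Psi$ among the pairs (20) with $C$ even and square integrable. A maximizer exists. Indeed, the constraints are weakly closed, $\Psi$ is weakly upper semicontinuous, and the bound $p(C,h)\le p(0,0)+\beta/2+\beta|h|$ shows that $\Psi\to-\infty$ as $\|C\|+q\to\infty$.

At a maximizer put $M=\mathbb E_hG_{C,h}\ge0$. The derivatives are

$$\frac{\delta\Psi}{\delta C(t)}=\frac\beta2\big[M(t)+\mathbb E_h\langle\sigma\rangle^2-q-C(t)\big],\qquad\frac{\partial\Psi}{\partial q}=\frac\beta2\big[\hat M(0)-\hat C(0)\big].$$

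If $\hat C(0)<1$, then $q=0$ and $C=M$. If $\hat C(0)=1$, varying $C$ gives $C=(M+c)_+$ for a constant $c$. Varying $q$ gives $\hat M(0)\le1$, with equality when $q>0$. So $c\ge0$, and $c=0$ when $q>0$. The case $q=0$, $c>0$ is impossible, since lowering $C$ by a small constant would raise $\Psi$. Thus $C=M$ in every case.

Now apply (12) with $K=\min(C,K_*)$ and $L=(C-K_*)_+$, and average over $h$. As $G_K\le K_*$, we get

$$L\le K_**L*C,\qquad\text{and hence}\qquad\hat L(0)\le\chi_*\,\hat L(0).$$

So $L=0$ and $C\le K_*$. Then $\hat C(0)<1$, $q=0$ and $C=G_C$, and the minimality of $K_*$ gives $C=K_*$. This proves the claim.

By (21) we conclude that $Q_\infty=K_*$, which gives the spectral representation in (C). The subsequence was arbitrary, so $Q\to K_*$ in probability in the perturbed model. By (18), $\mathbb E\langle\|R\|^2\rangle\to0$ there as well.

Finally we remove the perturbation. Let $\varphi(\delta)$ be $N^{-1}\mathbb E\ln Z$ for the action (19), and let $\varphi_0(\delta)$ be the same quantity without the oscillators. Both are convex in $\delta$, and they differ by $O(N^{-1/4})$. In either model the derivative is $\frac12\mathbb E\langle(1-\delta)\|R\|^2+\delta\|Q\|^2\rangle$. At $\delta=N^{-1/8}$ we therefore have

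$$\tfrac12\beta^2q_N=\varphi_0'(0)\le\frac{\varphi_0(\delta)-\varphi_0(0)}\delta\le\varphi'(\delta)+O(N^{-1/8})\longrightarrow0 .$$

This completes the proof of (C), and with it the proof of (B).

To conclude, at low temperature the SK model has glass order for every transverse field up to $1.500$, and none from $1.519$ on. The estimates of [2] and [4] are too low, while those of [5–7] are compatible with the bounds. We make no claim about the transition inside this window or about the critical exponents. The two bounds rest on only four spectral moments and one four-spin inequality, so there should be room to narrow the window further. It would also be interesting to extend (5) to other rotationally invariant couplings, such as those studied in [7].
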